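\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\h}{\mathfrak{H}}
\newcommand{\ring}{\mathfrak{o}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\vol}{\mathrm{vol}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Hilbert mock modular forms and central derivatives of $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
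\maketitle

\begin{abstract}
We determine the arithmetic nature of the Fourier coefficients of mock modular forms whose shadow is a Hilbert eigenform of weight $3/2$ coming from a Shimura curve. The base field is any totally real field other than $\Q$, so the Koecher principle forces these forms to have poles in the interior. We construct them with algebraic polar parts. We show that a coefficient is transcendental exactly when a local condition holds and the central derivative of the corresponding quadratic twist does not vanish. Moreover, the transcendental coefficients in different square classes are linearly independent over $\Qb$. Over $\Q$ the transcendence criterion is a theorem of J. Bruinier and K. Ono, whose proof depends on cusps. In place of the cusps we use an embedding of the Shimura curve into a fivefold that carries no modular forms of weight one.
\end{abstract}

\section{Introduction}\label{sec: intro}
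This paper is about the Fourier coefficients of mock modular forms over totally real fields. Over $\Q$ such coefficients are essentially the regularized Petersson products of the shadow with weakly holomorphic forms, and in two cases they are known to be governed by CM points.

In the first case the shadow is a definite binary theta series of weight one. M. Viazovska \cite{Vi}, W. Duke and Y. Li \cite{DL}, and S. Ehlen \cite{Eh} showed that one obtains logarithms of algebraic numbers. The Gross--Zagier conjecture on higher Green's functions, which motivated \cite{Vi}, has since been proved in \cite{Li}, \cite{BLY}. In the second case the shadow is an eigenform of weight $3/2$. Here J. Bruinier and K. Ono \cite{BO} proved that a coefficient is algebraic if and only if the central derivative of a twisted $L$-function vanishes, and Bruinier \cite{Br2} expressed the coefficients by periods.

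The proof in \cite{BO} uses harmonic Maass forms with poles at the cusps and the $q$-expansion principle on $X_0(N)$. Over a larger totally real field the former are excluded by the Koecher principle, and the latter is lost because Shimura curves are compact. The Whittaker forms of \cite{Br1} can serve as the input of a Borcherds lift, but they consist of a principal part only and have no further coefficients. To our knowledge no analogue of the Bruinier--Ono theorem has been available for these fields. We prove one, together with a linear independence statement.

Let $F$ be a totally real field of degree $d\geq2$, with ring of integers $\ring$ and ring of finite adeles $\A$. We write $m_1,\dots,m_d$ for the real conjugates of $m\in F$ and regard $F$ as a subfield of $\R$ through $m\mapsto m_1$. For $\tau\in\h^d$ put $y_j=\Im(\tau_j)$ and $q^m=\e(\sum m_j\tau_j)$, where $\e(x)=e^{2\pi ix}$. Set
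$$\kappa=(\tfrac12,\tfrac32,\dots,\tfrac32).$$
Denote by $S$ the space of cusp forms
\begin{equation}\label{eqn: g}
g(\tau)=\sum_{m_1<0<m_2,\dots,m_d}b(m)\,\e(m_1\overline{\tau}_1+m_2\tau_2+\dots+m_d\tau_d)
\end{equation}
for which $y_1^{-1/2}g\,d\overline{\tau}_1$ has weight $\kappa$ for some congruence subgroup. These are the functions $g_0(\delta_1\overline{\tau}_1,\delta_2\tau_2,\dots,\delta_d\tau_d)$, where $g_0$ is a holomorphic cusp form of parallel weight $3/2$ and $\delta\in F$ is negative exactly at the first place. The non-holomorphic Eichler integral of $g$ is
\begin{equation}\label{eqn: eichler}
g^-(\tau)=\sum_m b(m)\,q^m\int_{y_1}^\infty t^{-1/2}e^{4\pi m_1t}\,dt.
\end{equation}

A \emph{mock modular form with shadow $g$} is a meromorphic function $g^+$ on $\h^d$ such that $g^++g^-$ has weight $\kappa$ and
$$g^+(\tau)=\sum_{m\gg0}c(m)\,q^m$$
when all $y_j$ are large. The idea of escaping the Koecher principle by allowing interior poles appears, for Siegel modular forms, in the work of M. Westerholt-Raum \cite{WR}. A meromorphic modular form is called \emph{algebraic} if it is a quotient of holomorphic forms with algebraic Fourier coefficients. We call $g^+$ \emph{arithmetic} if near each point of $\h^d$ it is the sum of a holomorphic function and an algebraic meromorphic modular form of weight $\kappa$. This replaces the condition that the principal part be algebraic.

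Let $\Pi$ be a cuspidal representation of $\mathrm{PGL}_2$ over $F$ of parallel weight $2$ with $L(\Pi,1/2)\neq0$. Suppose that $\Pi$ transfers to a quaternion algebra $B$ which is split at the first real place and ramified at the other real places. The Shintani lifts from the Shimura curves of $B$ then give a non-zero space of eigenforms $S(\Pi)\subset S$; see Section \ref{sec: theta}. For $m\gg0$ let $\chi_{-m}$ be the quadratic character of $F(\sqrt{-m})/F$. We say that $g$ \emph{represents $m$ locally} if $m$ lies in the closure of $\{m'\,|\,b(m')\neq0\}$ in $\A$. For $g\in S(\Pi)$ this forces the root number of $\Pi\otimes\chi_{-m}$ to be $-1$.

\begin{theorem}\label{thm: main}
There is a constant $\Omega\in\C^\times$ with the following property. For every non-zero $g\in S(\Pi)$ with algebraic Fourier coefficients there exist arithmetic mock modular forms with shadow $g/\Omega$. Each of them can be corrected by a holomorphic modular form of weight $\kappa$ so that its coefficients $c(m)$ satisfy:
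\begin{description}
\item{(i)} $c(m)$ is transcendental if and only if $g$ represents $m$ locally and
$$L'(\Pi\otimes\chi_{-m},1/2)\neq0;$$
\item{(ii)} if $c(m^{(1)}),\dots,c(m^{(r)})$ are transcendental and the $m^{(k)}$ lie in distinct square classes, then $1,c(m^{(1)}),\dots,c(m^{(r)})$ are linearly independent over $\Qb$;
\item{(iii)} if $m/m'$ is a square in $F$, then $1,c(m),c(m')$ are linearly dependent over $\Qb$.
\end{description}
\end{theorem}

\begin{remark}
The proof gives a formula. By \eqref{eqn: period} and \eqref{eqn: coefficient}, the number $c(m)$ is congruent modulo $\Qb$ to a period of the third kind divided by a period of the first kind. The residues of the differential of the third kind form a Heegner divisor. For $F=\Q$ compare \cite{Br2}.
\end{remark}

\begin{remark}
The poles cannot be avoided. If $g^+$ were holomorphic, Koecher's argument would control $g^++g^-$ at every cusp, and Stokes' theorem would show that $g$ has Petersson norm zero. The holomorphic forms of weight $\kappa$ are combinations of unary theta series \cite{Wa}, so the correction in Theorem \ref{thm: main} affects only finitely many square classes. Neither fact is used below.
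\end{remark}

\begin{remark}
Let $g\in S$ lie in an irreducible automorphic representation which does not consist of unary theta series. Suppose that $d$ is odd or that the Shimura lift of $g$ is square integrable at some finite place. By \cite{Wa} and \cite{FH} there is $\delta\gg0$ such that $g(\delta\tau)$ lies in one of the spaces $S(\Pi)$. For the remaining eigenforms there is no Shimura curve, and we prove nothing about them. The method also gives no information on non-dihedral shadows of weight one, for which a conjecture is made in \cite{DL}.
\end{remark}

The main step is to control the algebraicity of a differential of the third kind on a curve without cusps. Its residues determine it only up to a holomorphic differential, and this ambiguity would destroy all information about $c(m)$. On the Shimura curve, differentials are orthogonal modular forms of weight one. We embed the curve into an orthogonal Shimura variety of dimension five, on which a meromorphic form of weight one \emph{is} determined by its poles. Returning to the curve requires a division by a theta series, and the zeros of that series are the poles of $g^+$.

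Enlarging a lattice in this manner goes back to R. Borcherds \cite{Bo}. It is applied to CM values in \cite{Vi}, \cite{Eh}, and in \cite{YZZ1} it is used to remove the first cohomology. On the curve our kernel is a derivative of S. Kudla's Green function \cite{Ku}. For $F=\Q$ its relation to the Shintani and Millson theta functions is studied in \cite{BF}, \cite{AGOR}, \cite{AS}.

Section \ref{sec: forms} fixes the algebraic structures on modular forms and Shimura varieties. Section \ref{sec: theta} introduces the theta kernel and the Shintani lift. In Section \ref{sec: periods} we prove a transcendence criterion for periods attached to divisors. The mock modular forms are constructed in Section \ref{sec: embedding}. Section \ref{sec: heegner} decides when a Heegner divisor vanishes, and Section \ref{sec: proof} puts these results together.

\medskip
\noindent{\bf Example.} Let $F=\Q(\sqrt5)$. The smallest conductor of an elliptic curve $E$ over $F$ is a prime $\mathfrak p$ of norm $31$, and this curve has $L(E,1)\neq0$ \cite{Bob}. Take for $B$ the algebra ramified at $\mathfrak p$ and at the second real place. Let $m\gg0$ be such that $\mathfrak p$ is inert in $F(\sqrt{-m})$. Then the twist of $E$ by $-m$ has odd analytic rank. This rank is at least $3$ if and only if $c(m)$ is algebraic for every $g$ as in Theorem \ref{thm: main}.

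\section{Hilbert modular forms and Shimura varieties}\label{sec: forms}
A function or differential form $f$ on $\h^d$ has weight $k\in\Z^d$ if $\gamma^*f=\prod_j(c_j\tau_j+d_j)^{k_j}f$ for all $\gamma$ in some congruence subgroup of $\mathrm{SL}_2(\ring)$. It has weight $k\in(\frac12+\Z)^d$ if $f\cdot\sum_{a\in\ring}q^{a^2}$ has weight $k+\frac12$. We never need to specify the level.

Let $\mathcal R$ be the ring of formal series $a(0)+\sum_{m\gg0}a(m)q^m$ with exponents in some fractional ideal. It is an integral domain. For $A,A'\in\mathcal R$ we write $A\equiv A'$ if $A-A'$ has algebraic coefficients.

\begin{lemma}\label{lemma: unique}
If $g_1^+$ and $g_2^+$ are arithmetic mock modular forms with the same shadow, then $g_1^+-g_2^+\equiv f_1$ for a holomorphic modular form $f_1$ of weight $\kappa$.
\end{lemma}
\begin{proof}
The difference $f=g_1^+-g_2^+$ is a meromorphic modular form. We may assume that it has a pole, so that there is a non-zero algebraic form $A$ of weight $\kappa$. By the $q$-expansion principle \cite{Ra} the varieties $Y=\Gamma\backslash\h^d$ have compatible models over $\Qb$ whose rational functions are the algebraic forms of weight $0$. The divisor of $A^2$, and hence that of $A$, is defined over $\Qb$. Take $\Gamma$ small and put $\mathcal M=\mathcal O_Y(\mathrm{div}A)$. As $d\geq2$, every meromorphic function on $Y$ is rational \cite{BB}. Thus $f$ is a rational section of $\mathcal M$.

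Along each component of its polar divisor $E$, the form $f$ has the same polar part as some algebraic form. So $E$ and the image of $f$ in $H^0(Y,\mathcal M(E)/\mathcal M)$ are defined over $\Qb$; this may be checked on finite covers of $Y$. Hence $f=f_0+f_1$ with $f_0$ algebraic and $f_1$ holomorphic. The expansion of $f_0$ lies in the integral domain $\mathcal R$ and is a quotient of two series fixed by $\mathrm{Aut}(\C/\Qb)$. Therefore $f_0\equiv0$.
\end{proof}

Let $(V,Q)$ be a quadratic space over $F$ of signature $(n,2)$ at the first real place, with $n\geq1$, and positive definite at the others. In particular $V$ is anisotropic. Put $(x,y)=Q(x+y)-Q(x)-Q(y)$ and
$$\D_V=\big\{[Z]\in\mathbb P(V\otimes_F\C)\;\big|\;(Z,Z)=0,\ (Z,\overline Z)<0\big\}.$$
For a neat compact open subgroup $U\subset\SO(V)(\A)$ the Shimura variety
$$X_V=\SO(V)(F)\backslash\,\D_V\times\SO(V)(\A)/U$$
is smooth and projective, and it has a canonical model over $F$. We replace $U$ by a smaller group whenever this is convenient. Let $\Ll$ be the tautological line bundle. Its sections, the modular forms of weight one, are functions of $(Z,h)$ homogeneous of degree $-1$ in $Z$.

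We use the following result of Harris and Milne (\cite{Ha}, \cite[Chapter III]{Mi}). An $\SO(V)$-equivariant vector bundle over $\Qb$ on the quadric $(Z,Z)=0$ gives a vector bundle on $X_V$ with a canonical model over $\Qb$. This construction is a tensor functor, commutes with morphisms of Shimura varieties and Hecke translations, and gives the tangent bundle its natural model. In particular $\Ll$ is defined over $\Qb$.

\begin{lemma}\label{lemma: vanishing}
If $n\geq5$, then $H^0(X_V,\Ll)=0$.
\end{lemma}
\begin{proof}
Since $X_V$ is compact, a non-zero section would generate a unitary lowest weight module of $\mathfrak{so}(n,2)$ of scalar weight $1$. The scalar weights of such modules form the set $\{0\}\cup[\frac{n-2}2,\infty)$; see \cite{EHW}.
\end{proof}

\section{Theta kernels and the Shintani lift}\label{sec: theta}
For $x\in V\setminus\{0\}$ put $Z^*=\overline Z/|(Z,\overline Z)|$, $R(x,Z)=2(x,Z)(x,Z^*)$ and
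\begin{equation}\label{eqn: xi}
\xi_x(\tau,Z)=\frac{q^{Q(x)}\,e^{-2\pi y_1R(x,Z)}}{(x,Z)}.
\end{equation}
The numerator is the Gaussian of the Siegel theta function. The denominator has zeros on $\D_V$ only if $Q(x)\gg0$. Since $R(x,Z)$ is divisible by $(x,Z)$, the difference $\xi_x-q^{Q(x)}/(x,Z)$ is smooth. For the same reason the form
\begin{equation}\label{eqn: dbar xi}
\db\xi_x=-4\pi\,q^{Q(x)}e^{-2\pi y_1R(x,Z)}\;\db\big(y_1(x,Z^*)\big)
\end{equation}
extends smoothly to $\h^d\times\D_V$. Here and below $\db$ is taken away from the poles.

Let $\Ss(V)$ be the space of locally constant, compactly supported functions on $V(\A)$. For $\varphi\in\Ss(V)^U$ and $m\in F$ define
$$\Xi_m=\sum_{\substack{x\in V\setminus\{0\}\\Q(x)=m}}\varphi(h^{-1}x)\,\xi_x,\qquad
\Theta=\sum_m\db\,\Xi_m=\Theta'\,d\overline\tau_1+\Theta''.$$
Thus $\Theta$ is a smooth $\db$-closed $(0,1)$-form on $\h^d\times X_V$ with values in $\Ll$, and $\Theta''$ is its component along $X_V$.

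The vector $Z^*$ lies in the complexified negative plane, while $\db Z^*$ is orthogonal to both $Z$ and $\overline Z$. By \eqref{eqn: dbar xi}, $\Theta'$ and $y_1^{-1}\Theta''$ are Siegel theta functions with a linear polynomial on the negative and on the positive subspace, respectively. Their transformation law (\cite[Section 4]{Bo}, \cite[Section 3]{Br1}) has, at the first place, the factors
$$(c\tau+d)^{n/2}(c\overline\tau+d)^2\quad\mbox{and}\quad(c\tau+d)^{n/2+1}(c\overline\tau+d).$$
It follows that $\Theta$ has weight
$$\kappa_n=(\tfrac n2,\tfrac n2+1,\dots,\tfrac n2+1).$$

If $m$ is not totally positive, then $\Xi_m$ is smooth. If $m\gg0$, it has poles on a reduced special divisor $\mathcal Z_m$. Locally it is the sum of a smooth section and of $q^m\sum\varphi(h^{-1}x)/(x,Z)$, taken over the finitely many $x$ of norm $m$ which are orthogonal to the given point. These finite sums define the \emph{polar part}
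$$P_m\in H^0\big(X_V,\Ll(\mathcal Z_m)/\Ll\big).$$

\begin{lemma}\label{lemma: polar}
Suppose that $n\geq2$ and that $\varphi$ has algebraic values. Then $P_m$ is defined over $\Qb$.
\end{lemma}
\begin{proof}
The components of $\mathcal Z_m$ are images of components of the Shimura varieties $X_{x^\bot}$ under Hecke translates of the natural map. It suffices to check the assertion at their generic points, after pulling back to $X_{x^\bot}$. There $P_m$ is an algebraic multiple of the section $1/(x,Z)$ of $\Ll\otimes\mathcal N$, where $\mathcal N$ is the normal bundle. This section comes from an $\SO(x^\bot)$-invariant section on the quadric of $x^\bot$ which is defined over $F$. So it is defined over $\Qb$.
\end{proof}

From now on $V$ denotes the trace zero subspace of $B$, with $Q$ the reduced norm. Then $n=1$, $\kappa_1=\kappa$, $G=\SO(V)=B^\times/F^\times$, and $X=X_V$ is a Shimura curve, in general disconnected. Complex conjugation acts on its canonical model by $\iota[Z,h]=[\overline Z,h]$; see \cite[Chapter II]{Mi}.

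Choose a determinant form on $V$ whose square is twice the Gram determinant; it is defined over $F$. The identity $\det(Z,dZ,v)=(Z,v)\,\varpi$, for all $v$, defines a nowhere vanishing $1$-form $\varpi$ of degree $1$ in $Z$. Multiplication by $\varpi$ is an isomorphism $\Ll\cong\Omega_X^1$ over $\Qb$, and we identify the two bundles.

Let $Z,Z'$ be the two isotropic directions orthogonal to a vector $x$ of norm $m$. The residue of $\varpi/(x,Z)$ at $[Z]$ is
$$\frac{\det(Z,x,Z')}{2m\,(Z,Z')}=\pm\frac1{\sqrt{-m}}.$$
For $m\gg0$ let $z_x\in\D_V$ be the point with residue $1/\sqrt{-m}$. Then $z_{-x}=\overline{z}_x$. Define the Heegner divisor
$$Y_m(\varphi)=\sum_{(x,h)}\varphi(h^{-1}x)\,[z_x,h],$$
where $(x,h)$ runs over the $G(F)$-orbits in $\{x\,|\,Q(x)=m\}\times G(\A)/U$. Since $\xi_{-x}=-\xi_x$, only the odd part of $\varphi$ contributes to $\Xi_m$. For odd $\varphi$ we have
\begin{equation}\label{eqn: residue}
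\mathrm{res}\,P_m=\frac{2}{\sqrt{-m}}\,Y_m(\varphi).
\end{equation}

Fix a $\Q$-valued Haar measure on $G(\A)$. For $1$-forms on $X$ put
$$\langle\eta,\alpha\rangle=\vol(U)\int_X\eta\wedge\alpha.$$
This does not change when $U$ is made smaller. The next theorem is a version of the computation of Shintani \cite{Sh}.

\begin{theorem}\label{thm: shintani}
Let $\alpha$ be an antiholomorphic differential on $X$. There is a form $g=g(\alpha,\varphi)\in S$ such that $\langle\Xi_m,\alpha\rangle$ is the $m$-th Fourier term of $g^-$ for every $m\in F$. Its coefficients are
\begin{equation}\label{eqn: b}
b(m)=-4\pi i\,\vol(U)\int_{C_m}\alpha,
\end{equation}
where $C_m$ is a sum of closed geodesics, weighted by values of $\varphi$, and $\iota C_m=C_m$.
\end{theorem}
\begin{proof}
We unfold $\int_X\Xi_m\wedge\alpha$ into a finite sum, over the orbits of pairs $(x,h)$, of the terms $\varphi(h^{-1}x)\int_{\Gamma_x\backslash\D_V}\xi_x\wedge\alpha$. Here $\Gamma_x$ is the stabilizer of the pair.

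Suppose that $m\gg0$. Each component of $\D_V$ is a disc with a coordinate $w$ centered at the pole of $\xi_x$. The form $\xi_x$ is $dw/w$ times a function of $|w|$, and $\alpha=\sum_{k\geq0}a_k\overline w^k\,d\overline w$. The angular integral vanishes.

The only other values taken by $Q$ on $V\setminus\{0\}$ have $m_1<0<m_2,\dots,m_d$. In this case choose a coordinate $z=re^{i\theta}$ on the conic, defined over $\R$, such that $\D_V=\C\setminus\R$ and
$$\xi_x=\frac{q^m}{\sqrt{|m_1|}}\,\exp\Big(-\frac{4\pi|m_1|y_1}{\sin^2\theta}\Big)\,\frac{dz}z.$$
The group $\Gamma_x$ acts by real dilations. For $0<\theta<\pi$ orient both halves of the line $e^{i\theta}\R^\times$ from $0$ to $\infty$. The integral $I$ of $\alpha$ over the quotient of this line by $\Gamma_x$ does not depend on $\theta$, and for $\theta=\pi/2$ the cycle is geodesic and invariant under $\iota$. Using
$$\int_0^\pi e^{-a/\sin^2\theta}\,d\theta=\sqrt\pi\int_a^\infty t^{-1/2}e^{-t}\,dt,$$
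we obtain
$$\int_{\Gamma_x\backslash\D_V}\xi_x\wedge\alpha=-4\pi i\,I\,q^m\int_{y_1}^\infty t^{-1/2}e^{4\pi m_1t}\,dt.$$
This gives \eqref{eqn: eichler} with the coefficients \eqref{eqn: b}. Differentiation in $\overline\tau_1$ shows that $\langle\Theta',\alpha\rangle=-\frac i2\,y_1^{-1/2}g$, so $g$ has the required transformation law. The expansions at the other cusps have the same shape, because they only involve other functions $\varphi$. Hence $g\in S$.
\end{proof}

The antiholomorphic differentials of all levels form a multiplicity free sum of irreducible representations of $G(\A)$. Let $\Aa(\Pi)$ be the summand attached to $\Pi$ by the Jacquet--Langlands correspondence. We define $S(\Pi)$ as the span of the forms $g(\alpha,\varphi)$ with $\alpha\in\Aa(\Pi)$. By Waldspurger \cite{Wa} it is non-zero, since $L(\Pi,1/2)\neq0$. The lift induces a map
\begin{equation}\label{eqn: howe}
\big(\Aa(\Pi)\otimes\Ss(V)\big)_{G(\A)}\longrightarrow S(\Pi),
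\end{equation}
which is equivariant for the metaplectic cover of $\mathrm{SL}_2(\A)$. The local components of $\Pi$ are tempered \cite{Bl}. For the dual pair $(\SO_3,\mathrm{Mp}_2)$ the full local theta lift of an irreducible tempered representation is irreducible (\cite{Wa}, \cite[Section 8]{GS}). So the source of \eqref{eqn: howe} is irreducible, and \eqref{eqn: howe} is an isomorphism. In particular, even functions $\varphi$ give zero in its source.

\section{Periods and divisor classes on Shimura curves}\label{sec: periods}
Call $\alpha\in\Aa(\Pi)$ \emph{algebraic} if $\langle\omega,\alpha\rangle\in\Qb$ for every holomorphic differential $\omega$ defined over $\Qb$. Since the Hecke correspondences are defined over $F$, the algebraic elements form a $G(\A)$-stable $\Qb$-structure $\Aa(\Pi)_{\Qb}$. We fix a non-zero algebraic $\alpha$ for the rest of the paper.

Let $U$ fix $\alpha$, let $J$ be the Jacobian of $X$, and let $\T$ be the Hecke algebra of level $U$ with coefficients in $\Qb$. It acts on forms, cycles and divisors by right translation. We write $\epsilon\mapsto\epsilon^t$ for the transpose. The algebra $\T$ commutes with $\iota$, so $H^1(X,\C)$ is the sum of two copies of $H^{0,1}(X)$. Neither of them has a constituent in common with $H^0(X,\C)$. Hence there is $\epsilon\in\T$ which annihilates $H^0(X,\C)$ and acts on $H^{0,1}(X)$ as a projector onto $\C\alpha$. Then
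$$\epsilon H^1(X,\C)=\C\alpha\oplus\C\iota^*\alpha.$$
This plane and its $\iota$-invariant line are defined over $\Qb$ in Betti cohomology. So we can write
\begin{equation}\label{eqn: mu}
\alpha+\iota^*\alpha=\mu\,\nu,
\end{equation}
where $\mu\in\C^\times$ and $\nu$ is a harmonic form with algebraic periods and $\iota^*\nu=\nu$.

By a divisor we now mean a $\Qb$-linear combination of points of $X(\Qb)$. Let $\mathrm{Pic}$ be the direct limit over $U$ of the groups $\mathrm{Pic}(X_{\Qb})\otimes\Qb$. For a divisor $D$ let $D_\alpha$ be the image of $\alpha\otimes[D]$ in $(\Aa(\Pi)_{\Qb}\otimes\mathrm{Pic})_{G(\A)}$. The algebra $\T$ acts on $J(\Qb)\otimes\Qb$ through its image in $\mathrm{End}\,H^1(X,\Qb)$, which is a product of matrix algebras. Therefore
\begin{equation}\label{eqn: component}
D_\alpha=0\quad\Longleftrightarrow\quad[\epsilon^tD]=0\ \mbox{ in }J(\Qb)\otimes\Qb.
\end{equation}
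Note that $\epsilon^tD$ has degree zero on each component of $X$.

Suppose that $D$ itself has degree zero on each component. Choose a differential $\eta$ over $\Qb$ with simple poles and residue divisor $D$, and set
$$\{D,\alpha\}=\langle\eta,\alpha\rangle\in\C/\Qb.$$
As $\alpha$ is algebraic, this class does not depend on $\eta$. It is $\Qb$-linear in $D$.

\begin{theorem}\label{thm: transcendence}
Let $D$ be a divisor of degree zero on each component, with $\iota D=-D$. Then $\{D,\alpha\}=0$ if and only if $D_\alpha=0$.
\end{theorem}
\begin{proof}
Suppose that $D_\alpha=0$. Then $\epsilon^tD$ is a $\Qb$-linear combination of divisors of functions $f$ defined over $\Qb$. Stokes' theorem gives
$$\int_X\frac{df}f\wedge\alpha=\int_Xd\big(\log|f|^2\,\alpha\big)=0.$$
Since $\epsilon\alpha=\alpha$, we get $\{D,\alpha\}=\{\epsilon^tD,\alpha\}=0$.

For the converse we may assume that $D\neq0$. We first express $\langle\eta,\alpha\rangle$ as a period. Let $\beta$ be a $1$-chain with algebraic coefficients and boundary $D$. Replacing it by $(\beta-\iota\beta)/2$, we may assume that $\iota\beta=-\beta$. Then $\int_\beta\nu=0$. Let $\gamma\in H_1(X\setminus|D|,\Qb)$ lift the Poincar\'e dual of $\nu$. The bilinear relation for differentials of the third kind reads
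$$\int_X\eta\wedge\nu\in\int_\gamma\eta\pm2\pi i\int_\beta\nu+2\pi i\,\Qb.$$
We remove the last term by adding to $\gamma$ an algebraic multiple of a loop around a pole of $\eta$. Since $\eta\wedge\iota^*\alpha=0$, formula \eqref{eqn: mu} gives
\begin{equation}\label{eqn: period}
\langle\eta,\alpha\rangle=\mu\,\vol(U)\int_\gamma\eta.
\end{equation}
The same formula holds for holomorphic differentials.

Now suppose that $\{D,\alpha\}=0$. After subtracting a holomorphic differential defined over $\Qb$ from $\eta$, we have $\langle\eta,\alpha\rangle=0$, and so $\int_\gamma\eta=0$. Consider the generalized Jacobian
$$1\to\mathcal T\to\Gg\to J\to0$$
with modulus $|D|$. We recall three facts about it \cite{Se}. First, $H_1(\Gg,\Z)=H_1(X\setminus|D|,\Z)$. Second, the characters of the torus $\mathcal T$ are the integral divisors $E$ supported on $|D|$ of degree zero on each component, and the push-out of $\Gg$ along $E$ has class $\pm[E]$ in $J^\vee=J$. Third, $\eta$ is an invariant differential on $\Gg$, and its restriction to $\mathcal T$ is given by its residue divisor $D$.

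Write $\gamma=\sum_{i=1}^rc_i\gamma_i$ with $c_i\in\Qb$ and integral cycles $\gamma_i$. The vector $v=(\gamma_1,\dots,\gamma_r)$ is a period of $\Gg^r$. It is annihilated by the linear form $\lambda=(c_1\eta,\dots,c_r\eta)$ on $\mathrm{Lie}\,\Gg^r$, which is defined over $\Qb$. By the analytic subgroup theorem of W\"ustholz \cite{Wu} there is a connected algebraic subgroup $\Gg'\subset\Gg^r$ over $\Qb$ such that
$$v\in\mathrm{Lie}\,\Gg'_\C\subset\ker\lambda.$$
Let $J'$ be the image of $\Gg'$ in $J^r$, let $p_i:J'\to J$ be the projections, and put $p=\sum c_ip_i\in\mathrm{Hom}(J',J)\otimes\Qb$.

The restriction $(c_1D,\dots,c_rD)$ of $\lambda$ to $\mathcal T^r$ vanishes on the Lie algebra of $\Gg'\cap\mathcal T^r$. It is therefore a $\Qb$-linear combination of characters $(E_1,\dots,E_r)$ which are trivial on $\Gg'\cap\mathcal T^r$. For such a character, $\Gg'$ splits the push-out of $\Gg^r$ over $J'$. This means that $\sum p_i^*[E_i]=0$. Consequently
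\begin{equation}\label{eqn: pullback}
p^*[D]=0.
\end{equation}

On the other hand, $v$ defines a class in $H_1(J',\Z)$, which $p_*$ maps to the Poincar\'e dual of $\nu$. The map $p_*$ respects the Hodge decomposition. So its image contains the duals of $\alpha$ and of $\iota^*\alpha$, that is, the whole of $\epsilon H_1(J,\C)$. Since $\mathrm{End}(J\times J')\otimes\Qb$ is semisimple, there is $p'\in\mathrm{Hom}(J,J')\otimes\Qb$ with $pp'p=p$. The identity $pp'\epsilon=\epsilon$ holds on $H_1(J,\C)$, and hence in $\mathrm{End}(J)\otimes\Qb$. The dual of $\epsilon$ is $\epsilon^t$, so \eqref{eqn: pullback} gives $\epsilon^t[D]=\epsilon^tp'^*p^*[D]=0$. By \eqref{eqn: component} we conclude that $D_\alpha=0$.
\end{proof}

\section{Embedding into a fivefold}\label{sec: embedding}
Let $W=V\oplus F^4$, where $F^4$ carries the sum of four squares. Then $X_W$ has dimension $5$ and $\kappa_5=\kappa+2$. We mark the objects of Section \ref{sec: theta} attached to $W$ by a superscript. Our first aim is to make the formal series $\sum\Xi^W_m$ modular by adding a series of sections defined over $\Qb$.

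\begin{theorem}\label{thm: primitive}
Let $\Phi\in\Ss(W)$ have algebraic values. There exist finitely many totally positive $m^{(a)}\in F$, holomorphic modular forms $f_a=\sum_{m\gg0}f_a(m)q^m$ of weight $\kappa+2$ with algebraic coefficients, and rational sections $t_m$ of $\Ll$ on $X_W$, with the following properties.
\begin{description}
\item{(i)} We have $t_m=0$ unless $m\gg0$. For $m\gg0$ the section $t_m$ is defined over $\Qb$ and has polar part $-P_m^W+\sum_af_a(m)P^W_{m^{(a)}}$.
\item{(ii)} The sums $\Xi_m^W+t_mq^m$ are the Fourier terms of $\Psi-\sum_af_a\,s_{m^{(a)}}$. Here $\Psi$ is a smooth section of $\Ll$ on $\h^d\times X_W$ of weight $\kappa+2$, and $s_{m^{(a)}}$ is a section on $X_W$ which is smooth apart from the polar part $-P^W_{m^{(a)}}$.
\end{description}
\end{theorem}
\begin{proof}
For fixed $\tau$ the form $\Theta''(\tau)$ is $\db$-closed on the compact manifold $X_W$. Hodge theory for the bundle $\Ll$ gives
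$$\Theta''(\tau)=H(\tau)+\db_{X_W}\Psi(\tau),$$
with $H(\tau)$ harmonic. The section $\Psi(\tau)$ is unique by Lemma \ref{lemma: vanishing}. Both $H$ and $\Psi$ are obtained from $\Theta''$ by continuous linear operators on $X_W$. So they are smooth in $\tau$ and have weight $\kappa+2$.

Since $\Theta^W$ is $\db$-closed, $\partial\Theta''/\partial\overline\tau_1=\db_{X_W}\Theta'$ and $\partial\Theta''/\partial\overline\tau_j=0$ for $j\geq2$. The harmonic parts of these equations show that $H$ is holomorphic in $\tau$. Their exact parts, together with Lemma \ref{lemma: vanishing}, give $\partial\Psi/\partial\overline\tau_1=\Theta'$ and $\partial\Psi/\partial\overline\tau_j=0$ for $j\geq2$. Thus
\begin{equation}\label{eqn: hodge}
\Theta^W=H+\db\Psi\quad\mbox{on }\h^d\times X_W.
\end{equation}

Let $\Psi_m$ and $H_mq^m$ be the $m$-th Fourier terms of $\Psi$ and $H$. By \eqref{eqn: hodge} the difference $\Psi_m-\Xi_m^W$ is holomorphic in $\tau$. Hence
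$$\Psi_m=\Xi^W_m+s_mq^m,\qquad\db s_m=-H_m,$$
where $s_m$ is independent of $\tau$. If $m$ is not totally positive, then $s_m$ is smooth. In this case $H_m$ is harmonic and exact, so $H_m=0$, and then $s_m=0$ by Lemma \ref{lemma: vanishing}.

If $m\gg0$, then $s_m$ is smooth apart from the polar part $-P_m^W$. So $H_m$ represents the image of $P_m^W$ under the connecting map
$$H^0\big(X_W,\Ll(\mathcal Z_m)/\Ll\big)\to H^1(X_W,\Ll).$$
By Lemma \ref{lemma: polar} all these classes are defined over $\Qb$. Choose the $m^{(a)}$ so that the $H_{m^{(a)}}$ form a basis of their span. Then $H_m=\sum_af_a(m)H_{m^{(a)}}$ with $f_a(m)\in\Qb$. The series $f_a$ are the coordinates of $H(\tau)$ in this basis, so they are holomorphic modular forms.

Put $t_m=s_m-\sum_af_a(m)s_{m^{(a)}}$. This section is annihilated by $\db$. It is therefore meromorphic, hence rational, and it has the polar part stated in (i). That polar part is defined over $\Qb$, and by Lemma \ref{lemma: vanishing} it determines $t_m$. So $t_m$ is defined over $\Qb$. Part (ii) holds by construction.
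\end{proof}

We now return to the curve.

\begin{theorem}\label{thm: mock}
Let $\varphi\in\Ss(V)$ be odd with algebraic values. Suppose that every divisor $Y_m=Y_m(\varphi)$ has degree zero on each component of $X$. Then there is an arithmetic mock modular form with shadow $g=g(\alpha,\varphi)$ whose coefficients satisfy
\begin{equation}\label{eqn: coefficient}
c(m)=-\frac2{\sqrt{-m}}\,\{Y_m,\alpha\}\quad\mbox{in }\C/\Qb.
\end{equation}
\end{theorem}
\begin{proof}
Let $C\in\mathcal R$ be a series without constant term whose coefficients represent the right hand sides of \eqref{eqn: coefficient}. For an integer $N\geq1$ put
$$\theta_N(\tau)=\sum_{p\in N\ring^4}q^{Q(p)}=\theta_1(N^2\tau).$$
This is a modular form of weight $2$ with constant term $1$. We apply Theorem \ref{thm: primitive} to the product $\Phi$ of $\varphi$ with the characteristic function of $N\widehat\ring^{\,4}$. For $U$ small enough there is a natural morphism $X\to X_W$ over $\Qb$, and it is compatible with $\Ll$.

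For $x\in V$, $p\in F^4$ and $[Z]\in\D_V$ we have $(x+p,Z)=(x,Z)$, and so $\xi_{x+p}=q^{Q(p)}\xi_x$. The terms with $x=0$ do not occur, because $\varphi(0)=0$. Hence no component of $X$ is mapped into a polar divisor, and
\begin{equation}\label{eqn: restriction}
\Xi_m^W\big|_X=\sum_{p\in N\ring^4}q^{Q(p)}\,\Xi_{m-Q(p)}.
\end{equation}
By \eqref{eqn: residue} the restriction of $P_m^W$ has simple poles with residue divisor
$$E_m=\sum_{\substack{p\in N\ring^4\\m-Q(p)\gg0}}\frac2{\sqrt{Q(p)-m}}\,Y_{m-Q(p)}.$$
Thus $-\{E_m,\alpha\}$ is the $m$-th coefficient of $\theta_NC$ modulo $\Qb$.

Choose $\lambda_a\in\C$ representing $\{E_{m^{(a)}},\alpha\}$ and define
$$M_N(\tau)=\Big\langle\Big(\Psi(\tau)-\sum_af_a(\tau)\,s_{m^{(a)}}\Big)\Big|_X,\ \alpha\Big\rangle-\sum_a\lambda_af_a(\tau).$$
Simple poles are integrable on $X$, so $M_N$ is a smooth modular form of weight $\kappa+2$. Its $m$-th Fourier term is
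$$\big\langle\Xi_m^W|_X,\alpha\big\rangle+\Big(\big\langle t_m|_X,\alpha\big\rangle-\sum_a\lambda_af_a(m)\Big)q^m.$$
By \eqref{eqn: restriction} and Theorem \ref{thm: shintani} the first summand is the $m$-th Fourier term of $\theta_Ng^-$. Here the series \eqref{eqn: eichler} converges normally, since \eqref{eqn: g} does and $1/|m_1|\ll m_2\cdots m_d$ on a fractional ideal. It follows that
$$A_N=M_N-\theta_N\,g^-$$
is holomorphic on $\h^d$ and has only totally positive exponents.

The differential $t_m|_X$ is defined over $\Qb$ and has simple poles with residue divisor $-E_m+\sum_af_a(m)E_{m^{(a)}}$. The numbers $f_a(m)$ are algebraic. So the $m$-th coefficient of $A_N$ is $-\{E_m,\alpha\}$ modulo $\Qb$. In other words,
\begin{equation}\label{eqn: congruence}
A_N\equiv\theta_N\,C\quad\mbox{for every }N.
\end{equation}

Set $g^+=A_1/\theta_1$. Then $g^++g^-=M_1/\theta_1$ has weight $\kappa$. The series $\theta_1^{-1}\in\mathcal R$ has integral coefficients and converges when all $y_j$ are large. So $g^+$ is a mock modular form, and $g^+\equiv C$. This proves \eqref{eqn: coefficient}.

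It remains to examine the poles. The function
$$\theta_NA_1-\theta_1A_N=\theta_NM_1-\theta_1M_N$$
is a holomorphic modular form, and by \eqref{eqn: congruence} it has algebraic coefficients. Given $\tau\in\h^d$, we have $\theta_N(\tau)\neq0$ for large $N$. In the decomposition
$$g^+=\frac{A_N}{\theta_N}+\frac{\theta_NA_1-\theta_1A_N}{\theta_1\theta_N}$$
the first term is then holomorphic near $\tau$, and the second is an algebraic modular form. Hence $g^+$ is arithmetic.
\end{proof}

\section{Non-vanishing of Heegner points}\label{sec: heegner}
Let $m\gg0$ and $K=F(\sqrt{-m})$. Suppose that $V$ contains a vector $x$ of norm $m$. Its stabilizer in $G$ is the torus $T=K^\times/F^\times$, and
$$Y_m(\varphi)=\sum_{h\in T(F)\backslash G(\A)/U}\varphi(h^{-1}x)\,[z_x,h].$$
By Shimura's reciprocity law, $\mathrm{Gal}(\Qb/K)$ acts on the points $[z_x,h]$ through left multiplication of $h$ by $T(\A)$. So it fixes $Y_m(\varphi)$. For odd $\varphi$ the relation $\overline z_x=z_{-x}$ gives $\iota Y_m(\varphi)=-Y_m(\varphi)$. Therefore
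\begin{equation}\label{eqn: galois}
\sigma Y_m(\varphi)=\chi_{-m}(\sigma)\,Y_m(\varphi),\qquad\sigma\in\mathrm{Gal}(\Qb/F),
\end{equation}
where $\sigma$ acts on the points and not on the coefficients.

We need the following results, which are collected in \cite[Chapter 1]{YZZ2}. The space of coinvariants $\Aa(\Pi)_{T(\A)}$ has dimension at most one. If it is non-zero, then by the theorem of Tunnell and Saito the function
$$L(\Pi_K,s)=L(\Pi,s)\,L(\Pi\otimes\chi_{-m},s)$$
has root number $-1$. In that case the Gross--Zagier formula of Yuan, Zhang and Zhang \cite[Theorem 1.2]{YZZ2} says that some $Y_m(\varphi)$ has a non-zero $\Aa(\Pi)$-isotypic component in $\mathrm{Pic}$ if and only if $L'(\Pi_K,1/2)\neq0$.

\begin{theorem}\label{thm: heegner}
Let $\varphi$ be odd with algebraic values and let $m\gg0$.
\begin{description}
\item{(i)} We have $Y_m(\varphi)_\alpha\neq0$ if and only if $g(\alpha,\varphi)$ represents $m$ locally and $L'(\Pi\otimes\chi_{-m},1/2)\neq0$.
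\item{(ii)} The classes $Y_{mu^2}(\varphi)_\alpha$, $u\in F^\times$, span a space of dimension at most one.
\end{description}
\end{theorem}
\begin{proof}
The bilinear map $(\alpha',\varphi')\mapsto Y_m(\varphi')_{\alpha'}$ is $G(\A)$-invariant. We extend it to complex coefficients. By the isomorphism \eqref{eqn: howe} it defines a linear map $\ell_m$ on $S(\Pi)$ with
$$\ell_m\big(g(\alpha',\varphi')\big)=Y_m(\varphi')_{\alpha'}.$$

Let $\psi$ be the standard character of $\A$. In the Weil representation an element $u\in\A$ of the unipotent subgroup multiplies $\varphi'(x)$ by $\psi(uQ(x))$. It multiplies each coefficient $b(m')$ by $\psi(um')$, and it multiplies $\ell_m$ by $\psi(um)$. So $\ell_m$ factors through the largest quotient $S(\Pi)_m$ on which $\A$ acts by the character $u\mapsto\psi(um)$.

A form $g$ vanishes in this quotient if and only if its average against $\psi(-um)$ over some compact open subgroup of $\A$ is zero. This happens exactly when $b(m')=0$ for all $m'$ in a neighborhood of $m$ in $\A$. Thus $g$ has non-zero image in $S(\Pi)_m$ if and only if $g$ represents $m$ locally.

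The corresponding quotient of $\Ss(V)$ is the space of locally constant, compactly supported functions on $\{x\in V(\A)\,|\,Q(x)=m\}$. If $V$ does not represent $m$, this set is empty by the Hasse--Minkowski theorem. Then $S(\Pi)_m=0$ and both assertions are trivial. Otherwise the set is $T(\A)\backslash G(\A)$, and \eqref{eqn: howe} gives
$$S(\Pi)_m\cong\Aa(\Pi)_{T(\A)}.$$
So $S(\Pi)_m$ has dimension at most one. When it is non-zero, $\ell_m$ is injective on it if $L'(\Pi_K,1/2)\neq0$, and $\ell_m=0$ otherwise. As $L(\Pi,1/2)\neq0$, the twist $\Pi\otimes\chi_{-m}$ then has root number $-1$, and
$$L'(\Pi_K,1/2)=L(\Pi,1/2)\,L'(\Pi\otimes\chi_{-m},1/2).$$
This proves (i). For (ii) observe that $Y_{mu^2}(\varphi)=\pm Y_m(\varphi')$ with $\varphi'(x)=\varphi(ux)$, and that the image of $\ell_m$ has dimension at most one.
\end{proof}

\section{Proof of Theorem 1}\label{sec: proof}
Let $\mu$ be the constant in \eqref{eqn: mu} and put $\Omega=(\pi\mu)^{-1}$. The cycles $C_m$ in \eqref{eqn: b} are invariant under $\iota$, so
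$$\int_{C_m}\alpha=\frac\mu2\int_{C_m}\nu.$$
Hence $\Omega\,g(\alpha,\varphi)$ has algebraic Fourier coefficients whenever $\varphi$ has algebraic values. Since $\Aa(\Pi)$ is irreducible, these forms span $S(\Pi)$ over $\C$, with our fixed $\alpha$. A form $g\in S(\Pi)$ with algebraic coefficients is therefore a $\Qb$-linear combination of them. So
$$g/\Omega=g(\alpha,\varphi)$$
for an odd function $\varphi$ with algebraic values.

Choose $U$ fixing $\alpha$ and $\varphi$, and let $\epsilon$ be as in Section \ref{sec: periods}. We have
$$g(\alpha,\epsilon^t\varphi)=g(\epsilon\alpha,\varphi)=g(\alpha,\varphi),\qquad Y_m(\epsilon^t\varphi)=\epsilon^tY_m(\varphi).$$
Replacing $\varphi$ by $\epsilon^t\varphi$, we may assume that all the divisors $Y_m=Y_m(\varphi)$ have degree zero on each component. Theorem \ref{thm: mock} now gives an arithmetic mock modular form with shadow $g/\Omega$ whose coefficients satisfy \eqref{eqn: coefficient}. By Lemma \ref{lemma: unique} every other arithmetic mock modular form with this shadow satisfies \eqref{eqn: coefficient} after a holomorphic modular form is subtracted.

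Let $m^{(1)},\dots,m^{(r)}$ be totally positive and let $a_1,\dots,a_r\in\Qb$. The divisor $\sum_ka_kY_{m^{(k)}}/\sqrt{-m^{(k)}}$ changes sign under $\iota$. Formula \eqref{eqn: coefficient} and Theorem \ref{thm: transcendence} show that
\begin{equation}\label{eqn: relations}
\sum_ka_k\,c(m^{(k)})\in\Qb\quad\Longleftrightarrow\quad\sum_k\frac{a_k}{\sqrt{-m^{(k)}}}\,(Y_{m^{(k)}})_\alpha=0.
\end{equation}
For $r=1$ this says that $c(m)$ is transcendental if and only if $(Y_m)_\alpha\neq0$. Together with Theorem \ref{thm: heegner}(i) it gives part (i).

The Galois action on $\mathrm{Pic}$ commutes with $G(\A)$. If the $m^{(k)}$ lie in distinct square classes, then by \eqref{eqn: galois} the classes $(Y_{m^{(k)}})_\alpha$ lie in distinct eigenspaces of $\mathrm{Gal}(\Qb/F)$. Those which are non-zero are therefore linearly independent, and \eqref{eqn: relations} gives part (ii). Part (iii) follows from \eqref{eqn: relations} and Theorem \ref{thm: heegner}(ii). $\Box$

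\end{document}
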